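# Bulk universality for tensor products of U(N) representations, up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose an irreducible component of $V_\lambda\otimes V_\mu$ with probability proportional to its dimension. We prove that its highest weight has discrete sine statistics at a fixed bulk location, with a polynomial rate. We assume only that $\lambda,\mu$ have size $O(N)$ and non-degenerate limit shapes. We deduce that Gorin's bulk universality theorem for the associated lozenge tilings holds up to and including the boundary row, as he conjectured. There is one exceptional configuration, at which the conjecture can fail.

## 1. Introduction

For a signature $\nu=(\nu_1\ge\dots\ge\nu_N)$ let $V_\nu$ be the irreducible representation of $U(N)$, and put
$$X(\nu)=\{\nu_i-i\},\qquad \mathbf m[\nu]=\frac1N\sum_{\ell\in X(\nu)}\delta_{\ell/N}.$$
The decomposition $V_\lambda\otimes V_\mu=\bigoplus c^\nu_{\lambda\mu}V_\nu$ defines a random signature,
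$$\mathbb P(\nu)=\frac{c^\nu_{\lambda\mu}\dim V_\nu}{\dim V_\lambda\dim V_\mu}.$$
Given $\nu$, choose a uniform Gelfand–Tsetlin pattern $\nu=\nu^N\succ\nu^{N-1}\succ\dots\succ\nu^1$. This is a lozenge tiling of a trapezoid, with a horizontal lozenge at $(x,n)$ exactly when $x\in X(\nu^n)$.

### Previous results

Gorin [G, Theorem 1.1, Corollary 1.6] proved that in the liquid region this tiling converges locally to the ergodic Gibbs measure, provided $\lim n/N<1$. His general theorem cannot hold in the top row, which may be deterministic. He conjectured that for tensor products it does hold there. Gorin and Petrov [GP] restated this conjecture. The closest other results are as follows.

- Aggarwal [Ag] proved bulk universality at interior liquid points of general simply connected domains. This gives no information on the law of the boundary row $\nu$.
- Gorin and Petrov [GP] proved the conjecture when one factor is a special character, generating noncolliding random walks. Schur–Weyl measures are treated in [BO, M]. These cases rest on determinantal formulas, which are not available for general $\lambda,\mu$.
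- For general $\lambda,\mu$ the law of large numbers is due to Bufetov and Gorin [BG]; see also [Bi, CNS]. Ahn [Ah] proved Airy statistics at the edge when there are sufficiently many factors.
- For the continuous analogue, a sum of two unitarily invariant random matrices, the local law is due to Bao, Erdős and Schnelli [BES2]. Bulk universality is due to Che and Landon [CL], under additional regularity assumptions.

To my knowledge the conjecture has remained open for general irreducible factors.

### New results

Let $N\to\infty$ along any sequence, with $\lambda=\lambda(N)$ and $\mu=\mu(N)$. We assume:

**(H)** $|\lambda_i|,|\mu_i|\le KN$ for a constant $K$, and $\mathbf m[\lambda]\to\mathbf m_1$, $\mathbf m[\mu]\to\mathbf m_2$ weakly. Neither limit is Lebesgue measure on an interval of length one.

Write $S_\alpha(z)=\int(z-t)^{-1}\alpha(dt)$ and
$$Y_\nu(z)=\prod_{\ell\in X(\nu)}\frac{Nz-\ell}{Nz-\ell-1}.$$
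There are probability measures $\alpha_N,\beta_N$ on $[-K-1,K+1]$ with $Y_\lambda=1+S_{\alpha_N}$ and $Y_\mu=1+S_{\beta_N}$; see Section 3. Under (H) they converge to the measures $\alpha,\beta$ given by $1+S_\alpha=\exp S_{\mathbf m_1}$ and $1+S_\beta=\exp S_{\mathbf m_2}$. The last condition in (H) says that neither $\alpha$ nor $\beta$ is a point mass.

With $\boxplus$ denoting free convolution, put
$$\mathcal Y_N=1+S_{\alpha_N\boxplus\beta_N},\qquad \mathcal Y=1+S_{\alpha\boxplus\beta}.$$
The limit $\mathbf m$ of $\mathbf m[\nu]$ is determined by $\exp S_{\mathbf m}=\mathcal Y$ [BG]. Its density is $\rho(E)=-\pi^{-1}\arg\mathcal Y(E+i0)$.

We use the following terms for a point $E_0\in\mathbb R$.

- It is *liquid* if $\mathcal Y(E_0+i\eta)$ has a finite non-real limit point as $\eta\downarrow0$.
- It is a *mirror point* if $\alpha$ is supported on two points $a,a'$, the measure $\beta$ is the translate of $\alpha$ by some $s$, and $E_0=a+a'+s$.
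- It is *regular* if it is liquid and not a mirror point.

In Section 2 we show that all but finitely many continuity points of $\rho$ with $0<\rho<1$ are regular. We also show that $\mathcal Y_N$ and $\mathcal Y$ extend analytically across regular points.

Let $\mathsf K_\theta(x)=\sin(\theta x)/(\pi x)$, with $\mathsf K_\theta(0)=\theta/\pi$.

**Theorem 1.** *Assume (H) and let $E_0$ be regular. There is $r>0$ such that the following holds for each $k$ and all sufficiently large $N$. Let $x_*\in\mathbb Z$ satisfy $|x_*/N-E_0|\le r$, and put $\theta=-\arg\mathcal Y_N(x_*/N)$. Then for all distinct integers $x_1,\dots,x_k$ with $|x_i-x_*|\le N^{0.48}$,*
$$\Big|\mathbb P\big(x_1,\dots,x_k\in X(\nu)\big)-\det\big[\mathsf K_\theta(x_i-x_j)\big]_{i,j=1}^k\Big|\le N^{-1/200}.$$
*In particular, if $x_*/N\to E_0$, then $X(\nu)-x_*$ converges to the discrete sine process of density $\rho(E_0)$.*

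For $\xi\in\mathbb C^+$ let $\mathbb P_\xi$ be the translation invariant ergodic Gibbs measure of complex slope $\xi$, as in [G, Section 4]. For finite $F\subset\mathbb Z^2$ let $\mathbb P_\xi(F)$ be the probability that every point of $F$ carries a horizontal lozenge. It is continuous in $\xi$.

**Theorem 2.** *Assume (H) and let $E_0$ be regular. Let $x_N,n_N$ be integers with $x_N/N\to E_0$ and $n_N/N\to1$. Let $F\subset\mathbb Z^2$ be finite, with $F+(x_N,n_N)$ contained in the rows $n\le N$. Then*
$$\mathbb P\big(\text{all points of }F+(x_N,n_N)\text{ carry horizontal lozenges}\big)\longrightarrow\mathbb P_{1/\mathcal Y(E_0)}(F).$$
*The same holds for random $\lambda,\mu$, if the bound in (H) holds almost surely and the convergence, to deterministic limits, holds in probability.*

The last sentence covers reducible factors and hence, by grouping, products of more than two factors.

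Neither exclusion can simply be dropped. If $V_\mu$ is one-dimensional, then $\nu$ is deterministic. For the mirror point take $N=2n$ and $\lambda=\mu=(N^n,0^n)$. Then $E_0=1/2$ is a liquid mirror point. The Littlewood–Richardson rule forces $\nu_i+\nu_{N+1-i}=2N$, so the sites $n-1$ and $n$ are both occupied or both empty. The limit there is not a sine process.

### Method

We work with Perelomov–Popov matrices, which Biane [Bi] introduced to this problem. Section 4 proves a local law for them. It adapts the Schwinger–Dyson approach of [PV] and the stability analysis of [BES1], where the two-point exception also appears, to matrices with noncommuting entries. Section 5 proves an eigenvector equidistribution estimate with two resolvents, following the idea of [CES].

Sections 6 and 7 replace the usual comparison with Dyson Brownian motion. We regard the *square root* of the local law of $X(\nu)$ as a fermionic wave function. Equidistribution shows that it almost minimizes the free hopping energy. It is therefore locally close to the Fermi sea, whose particles form the discrete sine process.

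## 2. Subordination

For a compactly supported probability measure $\alpha$ that is not a point mass,
$$H_\alpha(\omega):=\frac1{S_\alpha(\omega)}-\omega=-c_\alpha+\int\frac{\sigma_\alpha(dt)}{t-\omega},$$
where $c_\alpha\in\mathbb R$ and $\sigma_\alpha\ne0$ is a finite positive measure.

We use the subordination theorem [BB]. For $z\in\mathbb C^+$ the system
$$\omega_\beta=z+H_\alpha(\omega_\alpha),\qquad\omega_\alpha=z+H_\beta(\omega_\beta)\tag{2.1}$$
has a unique solution in $(\mathbb C^+)^2$. It is analytic in $z$, and
$$S_{\alpha\boxplus\beta}(z)=S_\alpha(\omega_\alpha)=S_\beta(\omega_\beta)=(\omega_\alpha+\omega_\beta-z)^{-1}.\tag{2.2}$$
The Jacobian of (2.1) is $J=1-H_\alpha'(\omega_\alpha)H'_\beta(\omega_\beta)$. We have
$$|H'_\alpha(\omega_\alpha)|\le\int\frac{\sigma_\alpha(dt)}{|t-\omega_\alpha|^2}=\frac{\operatorname{Im}\omega_\beta-\operatorname{Im}z}{\operatorname{Im}\omega_\alpha},\tag{2.3}$$
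with equality only if $\sigma_\alpha$ is a point mass. In particular $J\neq0$ for $z\in\mathbb C^+$.

For the pair $(\alpha_N,\beta_N)$ denote the solution by $\omega_A,\omega_B$ and the Jacobian by $J_N$. Put $m=\mathcal Y_N-1$. Fix $\eta_0=|E_0|+10(K+1)$ and let
$$\Omega=\{E+i\eta:\ |E-E_0|\le2r,\ 0\le\eta\le\eta_0\}.$$

**Lemma 2.1.** *Let $E_0$ be regular and $r\le1/2$ small. For large $N$ the functions $\omega_A,\omega_B,m$ extend analytically to a fixed neighbourhood of $\Omega$. They converge there uniformly to extensions of $\omega_\alpha,\omega_\beta,\mathcal Y-1$. On $\Omega$ the quantities $\operatorname{Im}\omega_A$, $\operatorname{Im}\omega_B$, $-\operatorname{Im}m$ and $|J_N|$ are bounded below by a positive constant.*

*Proof.* Take a sequence $z\to E_0$ along which $S_{\alpha\boxplus\beta}(z)$ has a non-real limit. By (2.2), $\omega_\alpha$ and $\omega_\beta$ stay bounded, so we may assume they converge. Also by (2.2), the sum of their limits has positive imaginary part. Thus one limit lies in $\mathbb C^+$, and by (2.1) so does the other. This gives a solution of (2.1) at $z=E_0$.

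Suppose $J=0$ at this solution. By (2.3), $\sigma_\alpha=v_\alpha\delta_{t_\alpha}$ and $\sigma_\beta=v_\beta\delta_{t_\beta}$. Put $p=\omega_\alpha-t_\alpha$ and $q=\omega_\beta-t_\beta$. Then $J=0$ reads $(pq)^2=v_\alpha v_\beta$, so $pq$ is real. By (2.1),
$$pq=(E_0-c_\alpha-t_\beta)p-v_\alpha=(E_0-c_\beta-t_\alpha)q-v_\beta.$$
Since $p,q$ are not real, $E_0=c_\alpha+t_\beta=c_\beta+t_\alpha$ and $v_\alpha=v_\beta$. So $\beta$ is the translate of $\alpha$ by $t_\beta-t_\alpha$, and $\alpha$ has two atoms, with sum $c_\alpha+t_\alpha$. This makes $E_0$ a mirror point, which is excluded.

Hence $J\ne0$. Since $H_{\alpha_N}\to H_\alpha$ and $H_{\beta_N}\to H_\beta$ locally uniformly on $\mathbb C^+$, the implicit function theorem gives uniformly convergent analytic solutions on a fixed disc around $E_0$. By uniqueness they are the subordination functions on the upper half of the disc. The same argument applies near every point of $\mathbb C^+$. Compactness finishes the proof. ∎

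Since $J\ne0$, the numbers $H'_\alpha(\omega_\alpha)$ and $H'_\beta(\omega_\beta)$ are not both $-1$ at $E_0$. Note that $1+H'_\alpha=-S'_\alpha/S_\alpha^2$. After exchanging $\lambda$ and $\mu$ if necessary, and shrinking $r$, we may therefore assume
$$|S'_{\alpha_N}(\omega_A(z))|\ge c>0\qquad\text{for }|z-E_0|\le2r.\tag{2.4}$$

**Duality.** The dual of $V_\nu$ has signature $\nu^\vee$ with $X(\nu^\vee)=-N-1-X(\nu)$. Put $z^\vee=-1-\bar z$. Then $Y_{\nu^\vee}(z^\vee)=1/\overline{Y_\nu(z)}$, and so $H_{\alpha^\vee}(\omega^\vee)=-\overline{H_\alpha(\omega)}$. Thus the dual pair has subordination functions $\omega_A^\vee,\omega_B^\vee$ at $z^\vee$, and
$$\mathcal Y_N^\vee(z^\vee)=1/\overline{\mathcal Y_N(z)}.\tag{2.5}$$
The derivatives $H'$ are replaced by their conjugates. Hence the conclusions of Lemma 2.1 and (2.4) hold for $(\lambda^\vee,\mu^\vee)$ near $-1-E_0$.

**Lemma 2.2.** *All but finitely many continuity points $E$ of $\rho$ with $0<\rho(E)<1$ are regular.*

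*Proof.* There is at most one mirror point. At a point $E$ as in the statement, $\arg\mathcal Y(E+i\eta)\to-\pi\rho(E)$. If $E$ is not liquid, then $|\mathcal Y|\to\infty$ or $\mathcal Y\to0$ along a sequence. By duality it suffices to treat the first case.

By (2.2) we may assume $\omega_\alpha\to a$ and $\omega_\beta\to b$, where $a,b$ are real and $a+b=E$. With $S=S_{\alpha\boxplus\beta}$,
$$\frac{\operatorname{Im}\omega_\alpha}{\operatorname{Im}(1/S)}=\frac{|S_\alpha(\omega_\alpha)|^2}{\int|\omega_\alpha-t|^{-2}\alpha(dt)}.$$
As $|S_\alpha(\omega_\alpha)|\to\infty$, only an arbitrarily small neighbourhood of $a$ matters in the numerator. By Cauchy–Schwarz the upper limit of the ratio is at most $\alpha\{a\}$. This ratio and its analogue for $\beta$ sum to at least $1$, by (2.2). So $\alpha\{a\}+\beta\{b\}\ge1$. Since neither measure is a point mass, there are finitely many such pairs. ∎

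## 3. Matrices with operator entries

### Notation

Let $V=V_\lambda\otimes V_\mu$, and let $\mathbb E$ be the normalized trace on $\mathcal A=\operatorname{End}V$. Let $\Pi_\nu$ be the isotypic projections. We identify a function $F(\nu)$ with $\sum F(\nu)\Pi_\nu$, so that $\mathbb EF$ is its expectation.

For $M\in\operatorname{Mat}_N(\mathcal A)=\operatorname{End}(V\otimes\mathbb C^N)$ put
$$\langle M\rangle=N^{-1}\sum_aM_{aa}\in\mathcal A,\qquad\|M\|_p=(\mathbb E\langle|M|^p\rangle)^{1/p},\qquad(M^t)_{ab}=M_{ba}.$$
Elements of $\mathcal A$ are viewed as scalar matrices. The functional $\mathbb E\langle\cdot\rangle$ is a trace, but $\langle\cdot\rangle$ itself is not cyclic. Transposition commutes with adjoints. It does not preserve the operator norm $\|\cdot\|$, but
$$\langle(M^t)^*M^t\rangle=\langle M^*M\rangle.\tag{3.1}$$

Call an operator on $V$ or $V\otimes\mathbb C^N$ *invariant* if it commutes with $U(N)$. If $M$ is invariant, so is $\langle M\rangle$. Define invariant self-adjoint matrices by
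$$A_{ab}=N^{-1}\pi_\lambda(e_{ba})\otimes1,\qquad B_{ab}=N^{-1}1\otimes\pi_\mu(e_{ba}),\qquad C=A+B.$$
Invariant elements of $\mathcal A$ commute with the entries of $C$ and with functions of $\nu$. For non-real $z$ put
$$G=(z-C)^{-1},\qquad\tilde G=(z+1-C^t)^{-1},\qquad g=\langle G\rangle,\qquad Y=Y_\nu(z).$$

### Spectra

Let $\nu+\square_x$ be obtained by moving a particle of $X(\nu)$ from $x-1$ to $x$. Let $\nu-\square_x$ be obtained by moving one from $x$ to $x-1$. Put
$$u_x(\nu)=\frac{\dim V_{\nu+\square_x}}{\dim V_\nu},\qquad d_x(\nu)=\frac{\dim V_{\nu-\square_x}}{\dim V_\nu},$$
with value $0$ when the move is impossible. By Pieri's rule, $\sum_xu_x=\sum_xd_x=N$.

The Casimir element $\sum e_{ab}e_{ba}$ acts on $V_\nu$ by
$$\sum_i\nu_i^2+\sum_{i<j}(\nu_i-\nu_j).\tag{3.2}$$
It follows that $C$ acts as $x/N$ on $V_{\nu+\square_x}\subset V_\nu\otimes\mathbb C^N$. Likewise $C^t-1$ acts as $x/N$ on $V_{\nu-\square_x}\subset V_\nu\otimes(\mathbb C^N)^*$.

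Let $P_x$ be the spectral projection of $C$ at $x/N$. Schur's lemma and a dimension count give $N\langle P_x\rangle=u_x$, and similarly for $C^t-1$. Weyl's dimension formula and partial fractions then give
$$Y=1+\sum_x\frac{u_x}{Nz-x}=1+g,\qquad Y^{-1}=1-\sum_x\frac{d_x}{Nz-x}=1-\langle\tilde G\rangle.\tag{3.3}$$
The same computation for one factor shows that $\langle f(A)\rangle=\int f\,d\alpha_N$ and $\langle f(B)\rangle=\int f\,d\beta_N$. It also shows that $A,B,A^t,B^t$ have norm at most $K+1$.

Below, $f$ and $h$ denote functions of $A$ with operator norm $O(1)$.

### Derivations

Let $\partial_{ab}=N[B_{ba},\cdot\,]$, acting on $\mathcal A$ and entrywise on matrices. The commutation relations of $\mathfrak{gl}_N$ give
$$\partial_{ab}f=0,\qquad\partial_{ab}B=[B,e_{ab}],\qquad\partial_{ab}G=G[B,e_{ab}]G.$$
For $T\in\mathcal A$ let $\nabla T$ be the matrix $(\partial_{ab}T)_{a,b}$, and put $\Gamma(T)=\langle(\nabla T)^*\nabla T\rangle$. For a matrix $M$ put
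$$\operatorname{div}M=N^{-2}\sum_{a,b}\partial_{ab}M_{ab}=\langle BM\rangle-\langle MB\rangle.$$
Since $\mathbb E\circ\partial_{ab}=0$, Cauchy–Schwarz gives
$$\mathbb E\operatorname{div}M=0,\qquad|\mathbb E(T\operatorname{div}M)|\le N^{-1}\|\nabla T\|_2\|M\|_2.\tag{3.4}$$
We compute with the two rules
$$N^{-2}\sum_{a,b}(Me_{ab}M')_{ab}=\langle M\rangle\langle M'\rangle,\qquad N\langle Me_{ab}M'\rangle=(M^tM'^t)_{ab}.\tag{3.5}$$

**Lemma 3.1.**

*(a) If $M$ is invariant, then $\langle\varphi(C)M\rangle=\langle M\varphi(C)\rangle$ for every function $\varphi$. Moreover $\|\langle GM\rangle\Pi_\nu\|\le\|M\|\,\langle|G|\rangle(\nu)$.*

*(b) $G^t=Y\tilde G$ and $(GB)^t=(B^t+\langle GB\rangle)\tilde G$. The same holds with $A$ in place of $B$.*

*(c) $N\nabla\langle Gf\rangle=(GB)^t(Gf)^t-G^t(BGf)^t$.*

*Proof.* (a) The element $T=\langle[\varphi(C),M]\rangle$ is invariant, so $T^*$ commutes with $C$. Hence $\mathbb ET^*T=\mathbb E\langle[\varphi(C),T^*M]\rangle=0$.

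Now write $G=U|G|$ with $U$ a unitary function of $C$. Then $\langle GM\rangle=\langle|G|^{1/2}UM|G|^{1/2}\rangle$. The map $M'\mapsto\Pi_\nu\langle|G|^{1/2}M'|G|^{1/2}\rangle\Pi_\nu$ is completely positive, so its norm is attained at $M'=1$.

(b) The $(a,b)$ entry of $(BG)^t-G^tB^t$ is
$$\sum_c[B_{bc},G_{ca}]=N^{-1}\sum_c(\partial_{cb}G)_{ca}=\langle GB\rangle G_{ba}-g(BG)_{ba}.$$
So $Y(BG)^t=G^tB^t+\langle GB\rangle G^t$. Add the same identity for $A$ and use $CG=zG-1$. This gives $G^t(z+1-C^t)=Y$, the first claim. Substituting it back gives $(BG)^t=\tilde G(B^t+\langle GB\rangle)$. Take the adjoint of this identity at $\bar z$ and use (a).

(c) This is the second rule in (3.5). ∎

### Concentration

Write $T\prec\zeta$, or $T=O_\prec(\zeta)$, if $\|T\|_p=O_{p,\varepsilon}(N^\varepsilon\zeta)$ for all $p<\infty$ and $\varepsilon>0$. This applies to matrices, elements of $\mathcal A$ and numbers. All estimates are uniform in $z$, $x_*$, $f$ and $h$.

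Every operator below has norm at most $N^{O(1)}$, and every $\zeta$ is at least $N^{-O(1)}$. If $U\prec\zeta$, then by Markov's inequality the spectral projection of $|U|$ on $(N^\varepsilon\zeta,\infty)$ has normalized trace smaller than any power of $N$. Hence for $U\prec\zeta$,
$$\begin{aligned}\|M\|_2\prec\zeta'&\ \Longrightarrow\ \|UM\|_2+\|MU\|_2\prec\zeta\zeta',\\ \langle M^*M\rangle\prec\zeta'&\ \Longrightarrow\ \langle M^*U^*UM\rangle\prec\zeta^2\zeta'.\end{aligned}\tag{3.6}$$

**Lemma 3.2.** *Let $T\in\mathcal A$ be invariant. Then $\|T-\mathbb ET\|_2\le\|\nabla T\|_2$. If $\Gamma(T)\prec\zeta^2$ and $\Gamma(T^*)\prec\zeta^2$, then $T-\mathbb ET\prec\zeta$.*

*Proof.* The operator $\sum\partial_{ba}\partial_{ab}$ is the Casimir of the action of $U(N)$ on $\mathcal A$ by conjugation in the factor $V_\mu$. By (3.2) its non-zero eigenvalues are at least $N$. The projection of $T$ on its kernel has the form $T'\otimes1$ and is invariant. By Schur's lemma it equals $\mathbb ET$. This proves the first claim.

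The second claim uses the moment iteration of [AS]. Taking real and imaginary parts, assume $T=T^*$ and $\mathbb ET=0$. Work in an eigenbasis of $T$. From $|s^k-t^k|^2\le k^2|s-t|^2(s^{2k-2}+t^{2k-2})$ and $(\partial_{ab}T)^*=-\partial_{ba}T$ we get
$$\|\nabla T^k\|_2^2\le2k^2\,\mathbb E\big(T^{2k-2}\Gamma(T)\big).$$
Apply the first claim to $T^k$ and use Hölder's inequality. This gives $\|T\|_{2k}^2\le\|T\|_k^2+2k^2\|\Gamma(T)\|_k$. Iterate over $k=2,4,8,\dots$. ∎

## 4. A local law

Put $\eta=|\operatorname{Im}z|$ and $R=(\omega_A-A)^{-1}$, where $\omega_A(\bar z)=\overline{\omega_A(z)}$. Let
$$\psi=N^{-1}\eta^{-3/2},\qquad\delta=(N\eta)^{-1}+\psi^2.$$

**Proposition 4.1.** *If $z$ or $\bar z$ lies in $\Omega$ and $\eta\ge N^{-0.6}$, then:*

*(a) $\langle|G|\rangle$, $\langle B|G|B\rangle$, $Y$ and $Y^{-1}$ are $O_\prec(1)$;*

*(b) $\|\langle Gf\rangle-\langle Rf\rangle\|_2\prec\delta$ and $\|\langle BGf\rangle-(z-\omega_A)\langle Rf\rangle\|_2\prec\delta$;*

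*(c) $\mathbb E\langle Gf\rangle-\langle Rf\rangle\prec\delta^2$.*

*Proof.* The argument is the same in both half-planes, so take $z=E+i\eta\in\Omega$. Every statement about $A$ has a counterpart with $A$ and $B$ exchanged, which we use freely.

**Step 1: exact equations.** Put
$$\Delta(f)=\langle Gf\rangle-\langle Rf\rangle,\qquad s_A=\Delta(\omega_A-A)=\langle GB\rangle-(z-\omega_A)g,\qquad Z(f)=\operatorname{div}(Gf).$$
By (3.5), $Z(f)=\langle GB\rangle\langle Gf\rangle-g\langle BGf\rangle$. By the definition of $\operatorname{div}$ and Lemma 3.1(a),
$$\langle BGf\rangle=Z(f)+\langle Gf(C-A)\rangle=Z(f)+\langle G(z-A)f\rangle-\langle f\rangle.\tag{4.1}$$
Combine these two identities and replace $f$ by $Rf$. We obtain
$$YZ(Rf)=s_A\langle GRf\rangle-g\Delta(f).\tag{4.2}$$
This identity is valid with any non-real number in place of $\omega_A$.

Since $g=m+\Delta(1)$, it can be rewritten as
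$$m\Delta(f)-\langle R^2f\rangle s_A=\mathcal R_A(f):=s_A\Delta(Rf)-\Delta(1)\Delta(f)-YZ(Rf).\tag{4.3}$$
By (2.2), $s_A+s_B=\Delta(1)/m$. Also $\langle R^2\rangle=m^2(1+H'_{\alpha_N}(\omega_A))$. So (4.3) with $f=1$ and its counterpart become
$$s_B-H'_{\alpha_N}(\omega_A)s_A=m^{-2}\mathcal R_A(1),\qquad s_A-H'_{\beta_N}(\omega_B)s_B=m^{-2}\mathcal R_B(1).$$
Since $|J_N|$ is bounded below, we conclude:

$(*)$ $\Delta(f)$ is a linear combination of $\mathcal R_A(f),\mathcal R_A(1),\mathcal R_B(1)$ with bounded scalar coefficients.

**Step 2: fluctuations.** Let $\Omega_\gamma=\Omega\cap\{\eta\ge N^{-\gamma}\}$ with $\gamma\le0.6$. In Steps 2 and 3 assume
$$\Theta:=1+\langle|G|\rangle+\langle|\tilde G|\rangle\prec\vartheta\quad\text{on }\Omega_\gamma,\qquad1\le\vartheta\le N^{0.01}.\tag{4.4}$$
By (3.3) and Lemma 3.1(a), $Y^{\pm1}\prec\vartheta$, and $\langle GM\rangle\prec\vartheta$ for bounded invariant $M$. Lemma 3.1(b), (3.1) and (3.6) then give
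$$G^t,\ (GB)^t\prec\vartheta/\eta,\qquad\langle G^*G\rangle\prec\vartheta/\eta,\qquad\langle AG^*GA\rangle\prec\vartheta^3/\eta.\tag{4.5}$$
For the last bound we used $(GA)^t=(A^t+\langle GA\rangle)\tilde G$ and $\langle\tilde G^*\tilde G\rangle\le\Theta/\eta$.

By Lemma 3.1(c) and Lemma 3.2,
$$\|\langle Gf\rangle-\mathbb E\langle Gf\rangle\|_2\le\|\nabla\langle Gf\rangle\|_2\prec\vartheta^{3/2}\psi.\tag{4.6}$$
For $f\in\{1,A\}$ the same formula, with (3.1), (3.6) and (4.5), gives $\Gamma(\langle Gf\rangle)\prec\vartheta^5\psi^2$. The adjoint $\langle Gf\rangle^*=\langle G(\bar z)f\rangle$ satisfies the same bound. Hence
$$g-\mathbb Eg\prec\vartheta^3\psi,\qquad s_A-\mathbb Es_A\prec\vartheta^3\psi.\tag{4.7}$$

**Step 3: means.** By (3.4) and (4.6),
$$\mathbb E\big(YZ(f)\big)\prec N^{-1}\vartheta^{3/2}\psi\,(\vartheta/\eta)^{1/2}\prec\vartheta^3\psi^2.$$
Let $\mathfrak d(z)$ be the supremum of $|\mathbb E\Delta(f)|$ over $\|f\|\le1$, plus its counterpart for $B$. Take expectations in $(*)$ and bound covariances by (4.6). This gives
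$$\mathfrak d\le O(\mathfrak d^2)+O_\prec(\vartheta^3\psi^2).\tag{4.8}$$

We claim that $\mathfrak d\to0$ uniformly on $\eta=\eta_0$. There $|\mathbb Eg|\ge|\operatorname{Im}\mathbb Eg|\ge1/(2\eta_0)$. So $\hat\omega_A=z-\mathbb E\langle GB\rangle/\mathbb Eg$ lies within $2(K+1)$ of $z$, and $\operatorname{Im}\hat\omega_A\ge\eta_0/2$.

Use (4.2) with $\hat\omega_A$ in place of $\omega_A$. Then $\mathbb Es_A=0$, and so
$$\mathbb E\langle Gf\rangle=\langle(\hat\omega_A-A)^{-1}f\rangle+o(1).$$
The same holds for $B$, and $\hat\omega_A+\hat\omega_B-z=1/\mathbb Eg$. Thus every subsequential limit of $(z,\hat\omega_A,\hat\omega_B)$ solves (2.1). By uniqueness, $\hat\omega_A-\omega_A\to0$ and $\hat\omega_B-\omega_B\to0$. This proves the claim.

The function $\mathfrak d$ is continuous, and $\vartheta^3\psi^2\le N^{-0.17}$. So (4.8) yields $\mathfrak d\prec\vartheta^3\psi^2$ on all of $\Omega_\gamma$.

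**Step 4: bootstrap.** Under (4.4), Steps 2 and 3 give $Y-\mathcal Y_N\prec N^{-0.07}$. Both $\mathcal Y_N$ and $1/\mathcal Y_N$ are bounded, and $|Y^{\pm1}|\le1+1/\eta$ always. Hence $Y^{\pm1}\prec1$ on $\Omega_\gamma$.

By functional calculus,
$$|G(E+i\eta)|\le\frac2{\eta_0}+5\int_\eta^{\eta_0}|G(E+is)|^2\,ds,\tag{4.9}$$
and likewise for $\tilde G$. By (3.3), $\langle|G|^2\rangle\le|Y|/s$ and $\langle|\tilde G|^2\rangle\le|Y|^{-1}/s$ at height $s$. Therefore $\Theta\prec1$ on $\Omega_\gamma$.

The quantity $\eta\,\Theta(E+i\eta)$ increases with $\eta$. So (4.4) holds on $\Omega_{\gamma+0.01}$ with $\vartheta=N^{0.01}$. Starting from $\Theta\le3$ on $\Omega_0$, finitely many steps give $\Theta\prec1$ on $\Omega_{0.6}$.

From now on $\vartheta=1$. The bound on $\langle B|G|B\rangle$ follows from (4.9) and the counterpart of (4.5). This proves (a).

**Step 5: improvement.** Solve (4.2) for $Z=Z(Rf)$. Each of the factors $Y^{-1}$, $s_A$, $\langle GRf\rangle$, $g$, $\Delta(f)$ is $O_\prec(1)$ and has gradient of $L^2$ norm $O_\prec(\psi)$. Here $\nabla Y^{-1}=-Y^{-1}(\nabla Y)Y^{-1}$. The Leibniz rule and (3.6) give $\|\nabla Z^*\|_2=\|\nabla Z\|_2\prec\psi$.

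Since $Z$ is itself a divergence, (3.4) gives
$$\|Z\|_2^2\le N^{-1}\|\nabla Z^*\|_2\,\|GRf\|_2\prec N^{-1}\psi\,\eta^{-1/2}=(N\eta)^{-2}.$$
By Steps 2 and 3 we have $s_A\prec\psi$, $\Delta(1)\prec\psi$ and $\|\Delta(f)\|_2\prec\psi$. So $\|\mathcal R_A(f)\|_2\prec\delta$, and $(*)$ gives the first bound in (b). The second follows from (4.1).

Finally, $\mathbb E(YZ)=\mathbb E(\Delta(1)Z)$ because $\mathbb EZ=0$. Cauchy–Schwarz now gives $\mathbb E\mathcal R_A(f)\prec\delta^2$, and $(*)$ gives (c). ∎

In particular $Y\to\mathcal Y$ in probability on an open set. Hence $\mathbf m[\nu]\to\mathbf m$ weakly in probability under our assumptions.

## 5. Equidistribution of eigenvectors

Fix $x_*$ as in Theorem 1 and put $E=x_*/N$. Let
$$\Lambda=\{x\in\mathbb Z:|x-x_*|\le N^{0.49}\},\qquad P_\Lambda=\sum_{x\in\Lambda}P_x,\qquad[f]=\frac{\langle f\,|\omega_A(E)-A|^{-2}\rangle}{\langle|\omega_A(E)-A|^{-2}\rangle}.$$

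**Proposition 5.1.** *For a bounded self-adjoint function $f_0$ of $A$,*
$$\|P_\Lambda(f_0-[f_0])P_\Lambda\|_2\prec N^{-0.51}.$$

*Proof.* Take $z=E+i\eta$ with $\eta=N^{-0.51}$, so that $\delta\asymp N^{-0.47}$. Choose the real constant $c$ so that $f=f_0-c$ satisfies $\mathbb E\langle f\operatorname{Im}G\rangle=0$. By Proposition 4.1(c) and Lemma 2.1, $c=[f_0]+O(\eta)$.

With $t_x=|z-x/N|$, define
$$Q=\mathbb E\langle(\operatorname{Im}G)f(\operatorname{Im}G)f\rangle=\eta^2\sum_{x,y}\frac{\|P_xfP_y\|_2^2}{t_x^2t_y^2},$$
$$W^2=\big\||G|^{1/2}f|G|^{1/2}\big\|_2^2=\sum_{x,y}\frac{\|P_xfP_y\|_2^2}{t_xt_y}.$$
Since $\|P_\Lambda fP_\Lambda\|_2^2\le4\eta^2Q$, it suffices to prove $Q\prec1$.

Let $z_1=z$ and $z_2\in\{z,\bar z\}$. Write $G_i,R_i,\omega_i$ for $G,R,\omega_A$ at $z_i$, and put $D=G_1fG_2$. By (3.5), the identity $\mathbb E\operatorname{div}(Dh)=0$ reads
$$\mathbb E\big[\langle G_1B\rangle\langle Dh\rangle-\langle G_1\rangle\langle BDh\rangle+\langle DB\rangle\langle G_2h\rangle-\langle D\rangle\langle BG_2h\rangle\big]=0.\tag{5.1}$$

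Replace the four one-resolvent factors by their scalar approximations from Proposition 4.1(b). Each error has the form $\mathbb E\langle TMDM'\rangle$, where $T\in\mathcal A$, $\|T\|_2\prec\delta$, $M\in\{1,B\}$ and $\|M'\|=O(1)$. By Hölder's inequality and Proposition 4.1(a), its modulus is at most
$$\big\|T\langle M|G|M\rangle^{1/2}\big\|_2\;W\,\eta^{-1/2}\|M'\|\prec\mathcal E:=\delta\eta^{-1/2}W.$$

Now use $(z_1-\omega_1-B)G_1=1-(\omega_1-A)G_1$ and replace $h$ by $R_1h$. Then (5.1) becomes
$$\mathbb E\langle Dh\rangle=\mathbb E\langle fG_2R_1h\rangle+\kappa\langle R_1R_2h\rangle+O_\prec(\mathcal E).\tag{5.2}$$
Here $\kappa=m(z)^{-1}\mathbb E\langle D(B-z_2+\omega_2)\rangle$ does not depend on $h$. The first term on the right is $O_\prec(1)$.

We bound $\kappa$ by taking $h=1$.

- If $z_2=\bar z$, then $\mathbb E\langle D\rangle=0$ by the choice of $c$. Also $\langle R_1R_2\rangle=\langle|R|^2\rangle$ is bounded below.
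- If $z_2=z$, then $\mathbb E\langle D\rangle=-\frac{d}{dz}\mathbb E\langle Gf\rangle$, with $f$ held fixed. By Proposition 4.1(c) and Cauchy's estimate this is $O_\prec(1+\delta^2/\eta)=O_\prec(1)$. Also $|\langle R^2\rangle|$ is bounded below, by (2.4).

In both cases $\kappa\prec1+\mathcal E$. Taking $h=f$ in (5.2) gives $\mathbb E\langle G_1fG_2f\rangle\prec1+\mathcal E$. Since $Q=\frac12\operatorname{Re}\mathbb E\langle GfG^*f-GfGf\rangle$, we get $Q\prec1+\mathcal E$.

It remains to bound $W$. Distinguishing whether $t_xt_y\le N^{-0.6}$ gives
$$\frac1{t_xt_y}\le\frac{N^{-0.6}}{t_x^2t_y^2}+N^{0.3}\Big(\frac1{t_x}+\frac1{t_y}\Big).$$
Since $\mathbb E\langle|G|\rangle\prec1$, this gives $W^2\prec N^{0.42}Q+N^{0.3}$. As $\delta\eta^{-1/2}\asymp N^{-0.215}$, we obtain $Q\prec1+\sqrt Q$. Therefore $Q\prec1$. ∎

## 6. A lower bound on the Hellinger affinity

Write $\mathcal Y_N(E)=\varrho e^{-i\theta}$. By Lemma 2.1, $\varrho^{\pm1}$ is bounded and $\theta$ stays in a compact subset of $(0,\pi)$.

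Let $I=\{x\in\mathbb Z:|x-x_*|\le N^{0.49}/2\}$, and let $p$ be the law of $X(\nu)\cap I$. Call $x$ a *bond* if $x-1,x\in I$. For $x\in\mathbb Z$ define
$$\operatorname{Aff}_x=\sum_\tau\sqrt{p(\tau)p(\tau^x)}\in[0,1].$$
The sum is over finite sets $\tau\subset\mathbb Z$ that contain $x-1$ but not $x$, and $\tau^x$ is obtained by moving that particle to $x$.

**Proposition 6.1.**
$$\sum_{\text{bonds }x}\Big(\mathbb E\big[\varrho^{-1}u_x+\varrho\,d_x\big]-2\operatorname{Aff}_x\Big)_+\prec N^{-0.02}.$$

*Proof.* Define weights
$$w(\nu,\nu')=N\|\Pi_{\nu'}A\Pi_\nu\|_2^2=\sum_{a,b}\mathbb E(\Pi_\nu A_{ab}\Pi_{\nu'}A_{ba}).$$
They are symmetric. They are also unchanged on passing to dual representations, since this replaces $\pi_\lambda(e_{ab})$ by minus its transpose and $\Pi_\nu$ by its transpose. For a bond $x$ put
$$w_x^\pm(\nu)=\sum_{y\notin\Lambda}w(\nu,\nu\pm\square_x\mp\square_y).$$
In these sums $|x-y|\ge N^{0.49}/2$. So the two moves commute, and the move at $y$ does not affect $I$.

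**Step 1: the total weights.** The matrix $A$ is invariant, so $\Pi_{\nu'}P_yAP_x\Pi_\nu=0$ unless $\nu+\square_x=\nu'+\square_y$. For $\nu\ne\nu'$ at most one pair $(x,y)$ satisfies this. Therefore
$$w_x^+(\nu)=N\,\mathbb E\langle\Pi_\nu P_xA(1-P_\Lambda)A\rangle.$$
Put $A_0=A-[A]$ and $\sigma_+=[A_0^2]$. The matrix
$$M=P_\Lambda A(1-P_\Lambda)AP_\Lambda-\sigma_+P_\Lambda=P_\Lambda(A_0^2-\sigma_+)P_\Lambda-(P_\Lambda A_0P_\Lambda)^2$$
satisfies $N\|M\|_2^2\prec N^{-0.02}$, by Proposition 5.1.

We compute $\sigma_+$, evaluating all functions at $E$. Let $\iota=\langle|\omega_A-A|^{-2}\rangle=|\operatorname{Im}m|/\operatorname{Im}\omega_A$. Then $[\,|\omega_A-A|^2]=1/\iota$ and $[\bar\omega_A-A]=m/\iota$. Using (2.2),
$$\sigma_+=\frac1\iota-\frac{|m|^2}{\iota^2}=\operatorname{Im}\omega_A\,\operatorname{Im}\omega_B\,\frac{|m|^2}{(\operatorname{Im}m)^2}.$$
This is bounded below. By (2.5), duality divides $|m|$ by $\varrho$ and $\operatorname{Im}m$ by $\varrho^2$. So the corresponding constant for the dual pair is $\sigma_-=\varrho^2\sigma_+$.

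Define $\varepsilon_x^\pm(\nu)$ by
$$w^+_x(\nu)=\sigma_+\mathbb P(\nu)u_x(\nu)\big(1+\varepsilon^+_x(\nu)\big),\qquad w^-_x(\nu)=\sigma_-\mathbb P(\nu)d_x(\nu)\big(1+\varepsilon^-_x(\nu)\big).$$
If the prefactor vanishes, so does the left side, and we set $\varepsilon_x^\pm=0$.

The projections $\Pi_\nu P_x$ are mutually orthogonal. They satisfy $N\mathbb E\langle\Pi_\nu P_x\rangle=\mathbb P(\nu)u_x$ and $N\mathbb E\langle\Pi_\nu P_xM\rangle=\sigma_+\mathbb P(\nu)u_x\varepsilon_x^+$. Bessel's inequality gives
$$\sigma_+^2\sum_{\text{bonds }x}\mathbb E\big[u_x(\varepsilon_x^+)^2\big]\le N\|M\|_2^2.$$
Adding $\square_{-N-x}$ to $\nu^\vee$ is the same as removing $\square_x$ from $\nu$. So this bound for the dual pair controls $\varepsilon^-$. Altogether,
$$\sum_{\text{bonds }x}\mathbb E\big[u_x(\varepsilon_x^+)^2+d_x(\varepsilon_x^-)^2\big]\prec N^{-0.02}.\tag{6.1}$$

**Step 2: Cauchy–Schwarz.** Fix a bond $x$. Consider all pairs $(\nu,\nu')$ with $\nu'=\nu+\square_x-\square_y$ for some $y\notin\Lambda$, and with $w=w(\nu,\nu')>0$. If $X(\nu)\cap I=\tau$, then $X(\nu')\cap I=\tau^x$. Summing over the pairs with a given $\tau$,
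$$\sum w\,\frac{\mathbb P(\nu)}{w_x^+(\nu)}\le p(\tau),\qquad\sum w\,\frac{\mathbb P(\nu')}{w_x^-(\nu')}\le p(\tau^x).$$
Apply Cauchy–Schwarz and sum over $\tau$:
$$\operatorname{Aff}_x\ge\sum_{(\nu,\nu')}\frac{w}{\sqrt{\sigma_+\sigma_-\,u_x(\nu)d_x(\nu')\,(1+\varepsilon^+_x(\nu))(1+\varepsilon^-_x(\nu'))}}.$$
In Weyl's formula for $u_x(\nu)d_x(\nu')$, all factors cancel except the one coupling the two moving particles. This leaves
$$\frac1{u_x(\nu)d_x(\nu')}=1-\frac1{(x-y)^2}\ge1-4N^{-0.98}.$$
Also $2/\sqrt{(1+a)(1+b)}\ge(1-a)+(1-b)$ for $a,b>-1$. Sum the first resulting term over $\nu'$ and the second over $\nu$. We get
$$2\operatorname{Aff}_x\ge(1-4N^{-0.98})\,\mathbb E\big[\varrho^{-1}u_x(1-(\varepsilon^+_x)^2)+\varrho\,d_x(1-(\varepsilon^-_x)^2)\big].$$
Since $\operatorname{Aff}_x\le1$, removing the prefactor costs $O(N^{-0.98})$ per bond. Now sum over bonds and use (6.1). ∎

## 7. Proof of Theorem 1

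Let $L=N^{0.48}$ and
$$\phi(t)=\Big(1+\frac{(t-x_*)^2}{L^2}\Big)^{-100},\qquad\chi=\phi^2,\qquad\phi_x=\phi(x+\tfrac12).$$
Put
$$e_\theta=\frac2\pi(\sin\theta-\theta\cos\theta)=\int_{-\theta}^\theta2(\cos t-\cos\theta)\frac{dt}{2\pi}.$$

**Lemma 7.1.** *There is a number $0\le\mathcal E\prec N^{-0.02}$ such that*
$$2\sum_x\phi_{x-1}\phi_x\operatorname{Aff}_x-2\cos\theta\sum_x\phi_x^2\,\mathbb P\big(x\in X(\nu)\cap I\big)\ge e_\theta\sum_x\phi_x^2-\mathcal E.\tag{7.1}$$

*Proof.* On the lower half-plane define $\Phi(y)=y/\varrho-\varrho/y-2\cos\theta\,\log y$, with the principal logarithm. At $y_*=\varrho e^{-i\theta}$ we have $\Phi'(y_*)=0$ and $-\pi^{-1}\operatorname{Im}\Phi(y_*)=e_\theta$. Since the derivative vanishes,
$$|\Phi(y)-\Phi(y_*)|=O\big((1+|y|^{-1})\,|y-y_*|^2\big).\tag{7.2}$$
By (3.3), for $v\in\mathbb C^+$,
$$\Phi(Y(v/N))=\varrho^{-1}-\varrho+\sum_x\frac{\varrho^{-1}u_x+\varrho\,d_x}{v-x}-2\cos\theta\sum_{\ell\in X(\nu)}\int_\ell^{\ell+1}\frac{dt}{v-t}.$$

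Integrate over the positively oriented circle $|v-x_*-iL|=L/2$. The residue theorem gives $\oint\chi=\int_{\mathbb R}\chi$, and $-\pi^{-1}\operatorname{Im}\oint\chi(v)(v-t)^{-1}dv=\chi(t)$ for real $t$. Hence
$$\sum_x\chi(x)(\varrho^{-1}u_x+\varrho\,d_x)-2\cos\theta\sum_{\ell\in X(\nu)}\int_\ell^{\ell+1}\chi=-\frac1\pi\operatorname{Im}\oint\chi(v)\Phi(Y(v/N))\,dv.\tag{7.3}$$
On the circle $\chi$ is bounded, and $\|Y(v/N)-y_*\|_2\prec N^{-0.44}$ by Proposition 4.1(b) and Lemma 2.1. By (7.2), (3.6) and $Y^{-1}\prec1$, the expectation of (7.3) is
$$e_\theta\int_{\mathbb R}\chi+O_\prec(LN^{-0.88})=e_\theta\int_{\mathbb R}\chi+O_\prec(N^{-0.4}).$$

Away from the bonds $\chi=O(N^{-4})$, and $\sum u_x=\sum d_x=N$. So we may restrict the left side of (7.3) to bonds and to particles in $I$, at cost $O(N^{-3})$. Now apply Proposition 6.1.

Finally, $\chi(x)=\phi_{x-1}\phi_x(1+O(L^{-2}))$ and $\int_x^{x+1}\chi=\phi_x^2(1+O(L^{-2}))$. These replacements cost $O(1/L)$ in total. ∎

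We now pass to the fermionic Fock space over $\ell^2(\mathbb Z)$. It has orthonormal basis $|\tau\rangle$, the wedge products in increasing order, and annihilation operators $a_x$. Recall that $\|\sum v_xa_x\|=\|v\|_{\ell^2}$. Define the unit vector
$$\Psi=\sum_\tau\sqrt{p(\tau)}\,|\tau\rangle.$$
A move between neighbouring sites produces no sign, so $(\Psi,a_x^*a_{x-1}\Psi)=\operatorname{Aff}_x$. For distinct $x_i\in I$,
$$\mathbb P\big(x_1,\dots,x_k\in X(\nu)\big)=\Big(\Psi,\prod_ia_{x_i}^*a_{x_i}\Psi\Big).\tag{7.4}$$

For $t\in[-\pi,\pi]$ let $b(t)=\sum_x\phi_xe^{-itx}a_x$. The left side of (7.1) equals
$$\int_{-\pi}^{\pi}2(\cos t-\cos\theta)\,\|b(t)\Psi\|^2\frac{dt}{2\pi}.$$
The anticommutation relations give $\|b(t)\Psi\|^2+\|b(t)^*\Psi\|^2=\sum\phi_x^2$. So (7.1) says exactly that
$$\int_{|t|>\theta}|\cos t-\cos\theta|\,\|b(t)\Psi\|^2dt+\int_{|t|<\theta}|\cos t-\cos\theta|\,\|b(t)^*\Psi\|^2dt\le\pi\mathcal E.\tag{7.5}$$

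Put $c_x=\sum_y\mathsf K_\theta(x-y)a_y$ and $c'_x=a_x-c_x$. Since $\phi$ is bounded and $O(1/L)$-Lipschitz, $\sum_y\mathsf K_\theta(x-y)^2(\phi_y-\phi_x)^2=O(1/L)$. Hence, in operator norm,
$$\phi_xc_x=\int_{|t|<\theta}e^{itx}b(t)\frac{dt}{2\pi}+O(L^{-1/2}),\qquad\phi_xc'_x=\int_{|t|>\theta}e^{itx}b(t)\frac{dt}{2\pi}+O(L^{-1/2}).$$
By Plancherel's theorem, the parts of these integrals within $1/L$ of $\pm\theta$ have norm $O(L^{-1/2})$. On the remaining set, $\int|\cos t-\cos\theta|^{-1}dt=O(\log L)$. Use Cauchy–Schwarz and (7.5) there. For $|x-x_*|\le L$ the number $\phi_x$ is bounded below, so
$$\|c_x^*\Psi\|+\|c'_x\Psi\|=O\big(\sqrt{\mathcal E\log L}+L^{-1/2}\big)\prec N^{-0.01}.\tag{7.6}$$

Convolution with $\mathsf K_\theta$ is an orthogonal projection. So the only non-zero anticommutators among $c,c'$ and their adjoints are
$$\{c_x,c_y^*\}=\mathsf K_\theta(x-y),\qquad\{c'_x,c_y'^*\}=\delta_{xy}-\mathsf K_\theta(x-y).$$
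Substitute $a=c+c'$ in (7.4) and move all factors $c^*$ and $c'$ to the right. By Wick's theorem the scalar term is $\det[\mathsf K_\theta(x_i-x_j)]$.

There are $O_k(1)$ other terms. Each is a bounded multiple of a product of contractions that ends with some $c^*_{x_i}$ or $c'_{x_i}$, or begins with the adjoint of one. By (7.6) each contributes $O_\prec(N^{-0.01})$. This proves Theorem 1. ∎

## 8. Proof of Theorem 2

We deduce the statistics of several rows from those of the top row; compare [H] for Wigner minors. Put $y_0=\mathcal Y(E_0)$. Since $\mathbb P_\xi$ is translation invariant, we may assume that the largest second coordinate in $F$ is $0$.

In Steps 1 and 2 the signatures $\lambda,\mu$ are deterministic and $n_N=N$. We show that the probability in Theorem 2 converges to a number $q(F,y_0)$ that depends only on $F$ and $y_0$.

**Step 1: distant particles.** Let $U_N=X(\nu)-x_N+\frac12$ and $\Sigma_N=\sum_{u\in U_N}1/u$. Let $U$ be the sine process on $\mathbb Z+\frac12$ of density $-\pi^{-1}\arg y_0$. We claim that, in law,
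$$(U_N,\Sigma_N)\longrightarrow\Big(U,\ -\log|y_0|+\lim_{T\to\infty}\sum_{u\in U,\,|u|\le T}\frac1u\Big),\tag{8.1}$$
where the inner limit is in $L^2$.

Take $L'=N^{0.47}$. By the definition of $Y$,
$$\log\Big|Y\Big(\frac{x_N+iL'}N\Big)\Big|=-\sum_{u\in U_N}\frac u{u^2+L'^2}+O(1/L').$$
The left side tends to $\log|y_0|$ in probability, by Proposition 4.1. Thus, in probability,
$$\Sigma_N=-\log|y_0|+\sum_{u\in U_N}\varphi(u)+o(1),\qquad\varphi(u)=\frac{L'^2}{u(u^2+L'^2)}.$$

The terms with $|u|>L/2$ contribute $O(L'^2/L^2)=o(1)$. For fixed $u$ we have $\varphi(u)\to1/u$. It remains to treat $T<|u|\le L/2$.

Under any discrete sine process this part of the sum has mean zero, because $\varphi$ is odd. Its variance is at most $\sum_{|u|>T}u^{-2}=O(1/T)$, because the matrix $\mathsf K_\theta(x-y)^2$ is positive semidefinite. By Theorem 1 with $k=1,2$, its second moment for $U_N$ is
$$O(1/T)+O(N^{-1/200}\log^2N).$$
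The same variance bound gives the $L^2$ limit in (8.1). Letting $N\to\infty$ and then $T\to\infty$ proves (8.1).

By Skorokhod's theorem we may assume that (8.1) holds almost surely. Then
$$\mathcal P_N(v)=\prod_{u\in U_N}\Big(1-\frac vu\Big)=e^{-v\Sigma_N}\prod_{u\in U_N}\Big(1-\frac vu\Big)e^{v/u}$$
converges locally uniformly. The limit is an entire function with zero set $U$, and its law depends only on $y_0$.

**Step 2: the rows just below the top.** We use Petrov's formula [P, Theorem 5.1], with its inner integral evaluated by residues. Given $\nu$, the horizontal lozenges in the rows $n<N$ form a determinantal process. With $j_i=N-n_i$ and $(\cdot)_j$ the rising factorial, its kernel at $(x_1,n_1;x_2,n_2)$ is
$$-\mathbf 1_{n_2<n_1}\mathbf 1_{x_2\le x_1}\frac{(x_1-x_2+1)_{n_1-n_2-1}}{(n_1-n_2-1)!}+\frac{j_1!}{(j_2-1)!}\,\frac1{2\pi i}\oint\frac{\mathcal Q(v)\,dv}{(v-x_1)_{j_1+1}}.$$
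The contour is a large circle. With $\mathsf p(v)=\prod_{\ell\in X(\nu)}(v-\ell)$ and $\mathsf s(v)=(v-x_2+1)_{j_2-1}$, the polynomial $\mathcal Q$ is
$$\mathcal Q(v)=\sum_{\ell\in X(\nu),\ \ell\ge x_2}\frac{\mathsf s(\ell)\,\mathsf p(v)}{(v-\ell)\,\mathsf p'(\ell)}.$$

The contour integral is a fixed linear combination of $\mathcal Q(x_1),\dots,\mathcal Q(x_1-j_1)$. For integer $v$ and large $N$, the residue theorem gives
$$\mathcal Q(v)=\mathbf 1_{v\ge x_2}\,\mathsf s(v)-\frac1{2\pi i}\int_{x_2-1/2-i\infty}^{x_2-1/2+i\infty}\frac{\mathsf s(z)}{v-z}\,\frac{\mathsf p(v)}{\mathsf p(z)}\,dz.$$
Shift the variables by $x_N-\frac12$. The ratio $\mathsf p(v)/\mathsf p(z)$ becomes a ratio of values of $\mathcal P_N$, and the line becomes $a+i\mathbb R$ for a fixed integer $a$. On this line
$$|\mathcal P_N(a+is)|=|\mathcal P_N(a)|\prod_{u\in U_N}\Big(1+\frac{s^2}{(u-a)^2}\Big)^{1/2}.$$
The limit of $\mathcal P_N(a)$ is non-zero, and $U$ is almost surely infinite. Keeping a large fixed number of factors therefore gives an integrable majorant.

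So all the kernel entries we need converge almost surely, as do the occupation variables in the top row. Conditional probabilities lie in $[0,1]$, so bounded convergence gives the limit $q(F,y_0)$.

**Step 3: random factors and general $n_N$.** For random $\lambda,\mu$ as in the theorem, the limit is still $q(F,y_0)$. To see this, condition on $(\lambda,\mu)$, pass to subsequences along which the convergence in (H) is almost sure, and use bounded convergence.

Now let $n=n_N$ with $n/N\to1$. Restriction to $U(n)$ commutes with tensor products. So the first $n$ rows form the pattern associated with $V_{\lambda'}\otimes V_{\mu'}$, where $\lambda',\mu'$ are dimension-weighted random components of the two restrictions.

By interlacing, the numbers of points of $X(\lambda')$ and $X(\lambda)$ in any half-line differ by at most $N-n=o(N)$. The same holds for $\mu$. Thus $\lambda',\mu'$ satisfy (H) with the same limits, and the limit is again $q(F,y_0)$.

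**Step 4: identification of the limit.** We use [G, Theorem 4.1], which in our notation says the following. Suppose the top row is $O(N)$ and $\mathbf m[\nu]\to\mathbf m$ in probability. Let $0<\kappa<1$, and suppose $z_\kappa\in\mathbb C^+$ solves
$$(z_\kappa-E_0)\big(\mathcal Y(z_\kappa)-1\big)=1-\kappa.$$
Then the probability of the pattern $F+(x_N,\lfloor\kappa N\rfloor)$ tends to $\mathbb P_{1/\mathcal Y(z_\kappa)}(F)$.

The function $\mathcal Y$ is analytic near $E_0$, and $\operatorname{Im}y_0<0$. So for $\kappa$ close to $1$ there is a solution
$$z_\kappa=E_0+\frac{1-\kappa}{y_0-1}+O\big((1-\kappa)^2\big)\in\mathbb C^+.$$
As $\kappa\uparrow1$ we have $\mathbb P_{1/\mathcal Y(z_\kappa)}(F)\to\mathbb P_{1/y_0}(F)$.

A diagonal argument now produces one sequence $n_N$ with $n_N/N\to1$ along which the probability tends to $\mathbb P_{1/y_0}(F)$. By Step 3 the limit along every such sequence is $q(F,y_0)$. Hence $q(F,y_0)=\mathbb P_{1/y_0}(F)$, which proves Theorem 2. ∎

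## References

[Ag] A. Aggarwal, *Universality for lozenge tiling local statistics*, Ann. of Math. 198 (2023); arXiv:1907.09991.

[Ah] A. Ahn, *Airy point process via supersymmetric lifts*, arXiv:2009.06839.

[AS] S. Aida, D. Stroock, *Moment estimates derived from Poincaré and logarithmic Sobolev inequalities*, Math. Res. Lett. 1 (1994).

[BB] S. Belinschi, H. Bercovici, *A new approach to subordination results in free probability*, J. Anal. Math. 101 (2007).

[BES1] Z. Bao, L. Erdős, K. Schnelli, *Local stability of the free additive convolution*, arXiv:1508.05905.

[BES2] Z. Bao, L. Erdős, K. Schnelli, *Local law of addition of random matrices on optimal scale*, arXiv:1509.07080.

[BG] A. Bufetov, V. Gorin, *Representations of classical Lie groups and quantized free convolution*, Geom. Funct. Anal. 25 (2015).

[Bi] P. Biane, *Representations of unitary groups and free convolution*, Publ. RIMS 31 (1995).

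[BO] A. Borodin, G. Olshanski, *Asymptotics of Plancherel-type random partitions*, arXiv:math/0610240.

[CES] G. Cipolloni, L. Erdős, D. Schröder, *Eigenstate thermalization hypothesis for Wigner matrices*, Comm. Math. Phys. 388 (2021).

[CL] Z. Che, B. Landon, *Local spectral statistics of the addition of random matrices*, arXiv:1701.00513.

[CNS] B. Collins, J. Novak, P. Śniady, *Semiclassical asymptotics of $\mathrm{GL}_N(\mathbb C)$ tensor products and quantum random matrices*, arXiv:1611.01892.

[G] V. Gorin, *Bulk universality for random lozenge tilings near straight boundaries and for tensor products*, Comm. Math. Phys. 354 (2017); arXiv:1603.02707.

[GP] V. Gorin, L. Petrov, *Universality of local statistics for noncolliding random walks*, Ann. Probab. 47 (2019); arXiv:1608.03243.

[H] J. Huang, *Eigenvalues for the minors of Wigner matrices*, Ann. Inst. H. Poincaré Probab. Statist. 58 (2022).

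[M] S. Mkrtchyan, *Entropy of Schur–Weyl measures*, arXiv:1107.1541.

[P] L. Petrov, *Asymptotics of random lozenge tilings via Gelfand–Tsetlin schemes*, Probab. Theory Related Fields 160 (2014).

[PV] L. Pastur, V. Vasilchuk, *On the law of addition of random matrices*, Comm. Math. Phys. 214 (2000).
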